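\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Rm}{\mathrm{Rm}}
\renewcommand{\qedsymbol}{q.e.d.}

\begin{document}

\title{Supersymmetric Black Holes without Axial Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

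\begin{abstract}
We show that the solutions of five-dimensional minimal supergravity which saturate the mass--charge inequality cannot be described by finitely many parameters, even when the topology is fixed. For every $d$ we construct a $d$-parameter family of pairwise non-isometric, asymptotically flat, supersymmetric black holes with a connected analytic horizon. They share their mass, charge, angular momenta and horizon area, and their only Killing field is the stationary one. We also obtain horizonless solitons with a single Killing field. The axial symmetry assumed in the classification of Katona--Lucietti \cite{KL} is therefore a real restriction, and the rigidity proved by Hirsch--Zhang \cite{HZ} in four spacetime dimensions has no analogue in this theory.
\end{abstract}


\maketitle

\section{Introduction}

The energy of an isolated gravitating system controls its charge. Gibbons and Hull \cite{GH}, and Gibbons, Hawking, Horowitz and Perry \cite{GHHP} for black holes, used Witten's spinorial method to prove
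\begin{equation}\label{BPS}
\cE\geq\sqrt{|\cP|^2+Q^2},
\end{equation}
where $(\cE,\cP)$ is the ADM energy-momentum and $Q$ is the total charge. Raulot \cite{R1} extended (\ref{BPS}) to purely electric spin initial data of every dimension $n\geq4$, and left open the description of the equality case.

Data with equality carry a supercovariantly constant spinor, and are called supersymmetric. For $n=3$ and a source-free Maxwell field they are now understood. After the work of Chru\'sciel, Reall and Tod \cite{CRT}, Hirsch and Zhang \cite{HZ} proved that they are slices of Majumdar--Papapetrou spacetimes. Such a spacetime is determined by the masses and positions of its black holes. In higher dimensions, the time-symmetric equality case has been studied by Raulot \cite{R2} and McCormick \cite{Mc}.

When $n\geq4$ and a magnetic field is present, Witten's identity acquires a term $F\wedge F$. For $n=4$, Gibbons, Kastor, London, Townsend and Traschen \cite{GKLTT} showed that this term is cancelled by the Chern--Simons coupling of minimal supergravity, and they proved the mass--charge inequality in that theory. Its asymptotically flat supersymmetric solutions have been classified under successively weaker hypotheses. Reall \cite{Re} proved uniqueness of the spherical black hole when the stationary Killing field is timelike in the whole exterior. Breunh\"older and Lucietti \cite{BL} removed this condition, assuming two axial symmetries. Katona and Lucietti \cite{KL} needed only one axial symmetry, preserving the spinor. In each case, the solutions of a given topology depend on finitely many parameters.

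Hawking's rigidity theorem does not provide an axial symmetry here, because the stationary field is null on the horizon. Whether regular solutions without axial symmetry exist has remained open; see \cite[Section 5]{KL}. The known black holes of this theory which have no such symmetry, or which contain free functions, are not smooth at the horizon \cite{HR,KL}. We answer this question, with the terminology fixed in Section \ref{Definitions}.

\begin{theorem}\label{BH}
For every integer $d\geq1$, five-dimensional minimal supergravity has a $d$-parameter family of asymptotically flat supersymmetric black holes, on a manifold independent of $d$, with the following properties.
\begin{enumerate}
\item[(i)] The horizon is connected, its sections are round $3$-spheres, and the solution extends analytically across it.
\item[(ii)] We have $\cP=0$ and $\cE=Q>0$.
\item[(iii)] Every Killing field of the exterior region is a constant multiple of the stationary one.
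\item[(iv)] Distinct members have non-isometric exteriors. All members have the same mass, charge, angular momenta and horizon area.
\end{enumerate}
\end{theorem}

The construction also works without a black hole.

\begin{theorem}\label{Solitons}
For every $d\geq1$ there is a $d$-parameter family of asymptotically flat supersymmetric solitons satisfying {\rm(ii)} and {\rm(iii)}. All members have the same mass, charge and angular momenta, and each is isometric to at most countably many others.
\end{theorem}

A supersymmetric solution is built on a hyperk\"ahler $4$-manifold \cite{GGHPR}. In the solitons of Bena--Warner \cite{BW} and Berglund--Gimon--Levi \cite{BGL}, the metric of this base changes sign across a hypersurface, the \emph{fold}, although the spacetime is smooth. Our solutions are deformations of one such soliton, along modes concentrated near the fold.

Several earlier works point to this flexibility. Hitchin \cite{Hi} introduced folded hyperk\"ahler metrics, and Biquard \cite{Bi} constructed infinite-dimensional families of them with a reflection symmetry across the fold. Niehoff and Reall \cite{NR} determined when a fold gives a smooth spacetime, and constructed solutions near a fold from Cauchy data. Tyukov, Walker and Warner \cite{TWW} studied infinite families of harmonic forms on folded Gibbons--Hawking spaces, and infinitely many metric moduli were predicted on these grounds \cite[Section 6.4]{Wa}. Bena, Bobev, Giusto, Ruef and Warner \cite{BBGRW} found an infinite-dimensional family of supertube geometries over a fixed base, smooth in six dimensions and subject to a functional version of the bubble equations. Black holes with one Killing field are also known numerically with anti-de Sitter asymptotics and scalar matter \cite{DHS}.

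The difficulty is global. The operator which gives infinitely many deformations of the base also gives infinitely many obstructions to solving the last supersymmetry equation. Our key formula (\ref{Key}) shows that the linearized obstruction is, up to a compact operator, a positive function times a second derivative along the circle symmetry of the background. Hence all obstructions of high frequency can be removed by changing the magnetic field. Section \ref{Fold} develops the analysis across the fold and deforms the base. Section \ref{Proofs} solves the remaining equations and proves both theorems.

\section{Notations and definitions}\label{Definitions}

The equations of minimal supergravity, for a Lorentzian metric $\g$ and a $2$-form $F$ on an oriented $5$-manifold, are
\begin{equation}\label{SUGRA}
\mathfrak{Ric}=6\,F\circ F-|F|^2\g,\qquad dF=0,\qquad d*F+2F\wedge F=0.
\end{equation}
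Here $(F\circ F)_{\alpha\beta}=F_{\alpha\gamma}F_\beta{}^\gamma$ and $|F|^2$ is its trace. With this normalization, $\cE$, $\cP$ and $Q$ are defined as in \cite{R1}.

Let $h$ be a hyperk\"ahler metric with K\"ahler forms $X^1,X^2,X^3$. Equivalently, the $X^i$ are closed and $X^i\wedge X^j=2\delta_{ij}\,\mathrm{vol}$ for a volume form $\mathrm{vol}$, which we use to define the Hodge star. Suppose that a function $Z$, a $2$-form $\Theta$ and a $1$-form $\omega$ satisfy
\begin{equation}\label{System}
d\Theta=0,\qquad\Theta\wedge X^i=0,\qquad d*dZ+\Theta\wedge\Theta=0,\qquad(d\omega)^-=\tfrac32Z\Theta,
\end{equation}
where the minus sign denotes the anti-self-dual part, and that $Zh$ is positive definite. By \cite{GGHPR}, the pair
\begin{equation}\label{Ansatz}
\g=-Z^{-2}(dt+\omega)^2+Zh,\qquad F=\tfrac12\,d\big(Z^{-1}(dt+\omega)\big)-\tfrac12\Theta
\end{equation}
solves (\ref{SUGRA}) and has a supercovariantly constant spinor. The orientation is that of $Z\,dt\wedge\mathrm{vol}$, up to a fixed sign. We allow $h$ to be negative definite. Indeed, changing the signs of $h$, $Z$ and $\Theta$ preserves (\ref{System}) and $\g$, and reverses both $F$ and the orientation.

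A \emph{supersymmetric exterior} is a smooth solution of (\ref{SUGRA}) on a product of $\R$ with a $4$-manifold, of the form (\ref{Ansatz}) on a dense open set. We require the slices $\{t=\mathrm{const}\}$ to be complete spacelike Cauchy hypersurfaces with an asymptotically flat end. It is a \emph{soliton} if the slices have no other end. It is a \emph{black hole} if they have one other end, at which the solution extends across a future event horizon. A \emph{$d$-parameter family} is parametrized by an open set of $\R^d$, smoothly for the $C^2_{\rm loc}$ topology.

We now describe the soliton to be deformed, which belongs to the class of \cite{BW,BGL}. In $\R^3$, let $y_0=0$, $y_1=(0,1,0)$, $y_2=(0,0,1)$ and $r_j=|y-y_j|$, and put
\[
H=\frac1{r_1}+\frac1{r_2}-\frac1{r_0}.
\]
Take the circle bundle over $\R^3\setminus\{y_0,y_1,y_2\}$ with connection $\theta$ and curvature $d\theta=-\star dH$, where $\star$ is the Euclidean star. Let $T$ generate the circle action, with $\theta(T)=1$ and period $4\pi$. Adding a fixed point over each $y_j$ gives the simply connected Gibbons--Hawking manifold $\Sigma$, with
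\[
X_0^i=\theta\wedge dy^i+H\star dy^i,\qquad h_0=H^{-1}\theta^2+H|dy|^2 .
\]
The group $H_2(\Sigma)$ is generated by the spheres over the segments $[y_0,y_1]$ and $[y_0,y_2]$. At infinity $h_0=\delta+O(|x|^{-4})$, in coordinates $x\in\R^4$ with $|x|^2\sim4|y|$. A tensor has \emph{weight} $n\in\mathbb{Z}$ if $T$ acts on it by $in/2$. We denote by $p$ the fixed point over $y_1$.

Inversion in the unit sphere maps $\{H=0\}\subset\R^3$ to the level set $r_1^{-1}+r_2^{-1}=1$. The only critical value of $r_1^{-1}+r_2^{-1}$ is $2\sqrt2$. So $\{H=0\}$ is a regular level set, and it is a sphere enclosing only $y_0$. Its preimage $S\cong S^3$ in $\Sigma$ is the fold. By van Kampen's theorem, the outer component $\Sigma_+$ of $\Sigma\setminus S$ is simply connected. We fix a thin invariant collar of $S$ and an invariant cutoff $\zeta$ supported in it, equal to $1$ near $S$.

For $k=(k_1,k_2)\in\R^2$, set
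\[
K=\sum_{j=1}^2\frac{k_j}{r_j},\qquad L=1-\sum_{j=1}^2\frac{k_j^2}{r_j},\qquad M=\sum_{j=1}^2\Big(\frac{k_j^3}{2r_j}-\frac{3k_j}2\Big),
\]
and define
\begin{gather*}
\Theta_k=d\Big(\frac KH\theta\Big)+\star dK,\qquad Z_k=\frac{K^2}H+L,\qquad\omega_s=\Big(\frac{K^3}{H^2}+\frac{3KL}{2H}\Big)\theta,\\
\Omega_k=d\omega_s-\partial_iM\,X_0^i+\tfrac32\star(L\,dK-K\,dL).
\end{gather*}
Repeated indices are summed. These are the standard solutions of (\ref{System}) on a Gibbons--Hawking base \cite{GGHPR}, with the closed form $\Omega_k$ in place of $d\omega$. They are unchanged by the substitution
\begin{equation}\label{Shift}
(K,L,M)\mapsto\big(K-cH,\ L+2cK-c^2H,\ M+\tfrac32cL+\tfrac32c^2K-\tfrac12c^3H\big).
\end{equation}
For $c=k_j$ the three new functions are regular at $y_j$. Since $1/H$ and $\theta/H$ are smooth at the fixed points, $\Theta_k$, $Z_k$ and $\Omega_k$ are smooth on $\Sigma\setminus S$. The form $\Omega_k-d(\zeta\omega_s)$ is smooth on $\Sigma$.

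\begin{lemma}\label{Background}
The map $k\mapsto[\Omega_k-d(\zeta\omega_s)]\in H^2(\Sigma,\R)$ has a nondegenerate zero at $k^0=(\sqrt3,\sqrt3)$. For $k=k^0$, the function $W=K^2+HL$ is positive, and $Z_kh_0$ is positive definite on $\Sigma\setminus S$. Moreover $\Omega_{k^0}=d\omega_0$, where $\omega_0-\zeta\omega_s$ is smooth, $\omega_0=O(|x|^{-3})$, and the metric {\rm(\ref{Ansatz})} satisfies $\g^{-1}(dt,dt)\leq-1/2$.
\end{lemma}

\begin{proof}
Let $\omega_T=\omega_s(T)+M$, which is invariant under (\ref{Shift}). Then
\begin{equation}\label{OmegaSplit}
\Omega_k=d(\omega_T\theta)+\star\big(M\,dH-H\,dM+\tfrac32(L\,dK-K\,dL)\big).
\end{equation}
So the two periods are $\pm4\pi(\omega_T(y_j)-\omega_T(y_0))$. Using (\ref{Shift}), we find
\[
\omega_T(y_1)-\omega_T(y_0)=\tfrac32k_1-\tfrac12k_2^3+\tfrac1{2\sqrt2}(k_2-k_1)^3,
\]
and symmetrically for $y_2$. Both expressions vanish at $k^0$, where the Jacobian determinant is $(9-81)/4\neq0$.

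Take $k=k^0$, and write $u=1/r_0$, $v_j=1/r_j$ and $U=v_1+v_2$. Then $W=H+3uU$. We have $r_0W=(r_0+3)U-1>0$, because $U\geq2/(r_0+1)$. At $y_0,y_1,y_2$, the function $Z=W/H$ takes the values $-5,4,4$. Hence $Zh_0>0$.

The last term of (\ref{OmegaSplit}) is $\frac{3\sqrt3}2\sum_j\star\big((u-1)dv_j-(v_j-1)du\big)$. Put $s_j=r_0+r_j$ and $t_j=r_0-r_j$, and let $\phi_j$ be the suitably oriented angle around the line $y_0y_j$. In the spheroidal coordinates $(s_j,t_j,\phi_j)$ one checks that a primitive is
\[
\hat\omega=\tfrac{3\sqrt3}2(\varpi_1+\varpi_2),\qquad\varpi_j=\tfrac12uv_j(s_j-1)(1-t_j^2)\,d\phi_j .
\]
The form $\varpi_j$ is smooth away from the centres and bounded, with Euclidean norm given by $|\varpi_j|^2=\frac{s_j-1}{s_j+1}(1-t_j^2)u^2v_j^2$. For $\omega_0=\omega_T\theta+\hat\omega$ we obtain
\begin{align*}
-W\g^{-1}(dt,dt)&=HZ^3-H^2\omega_T^2-|\hat\omega|^2\\
&=H+63uU-\tfrac{27}4\Big(\sum_juv_j(s_j-1)\Big)^2-\tfrac{27}4|\varpi_1+\varpi_2|^2 .
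\end{align*}
Now $(s_j-1)^2+1-t_j^2\leq s_j^2-t_j^2=4r_0r_j$. By the Cauchy--Schwarz inequality, the right-hand side is at least $H+9uU\geq W$. Thus $\g^{-1}(dt,dt)\leq-1$. Finally, $\omega_0$ tends to zero at the fixed points and $d\omega_0$ is smooth there. Adding a uniformly small exact form, supported near these points, makes $\omega_0$ smooth there.
\end{proof}

\section{The supersymmetry equations across the fold}\label{Fold}

\subsection{Cancellation of the poles}

A \emph{folded triple} consists of three closed $2$-forms on $\Sigma$ which are hyperk\"ahler off $S$, and which on the collar satisfy
\begin{equation}\label{Folded}
X^i=e^0\wedge e^i+H\star e^i,\qquad h=H^{-1}(e^0)^2+H\sum_i(e^i)^2 .
\end{equation}
Here $e^0,\dots,e^3$ is a smooth coframe with dual frame $e_0,\dots,e_3$, the form $e^0$ is proportional to $\theta$ at the points of $S$, and $\star e^1=e^2\wedge e^3$ cyclically. A form is \emph{horizontal} if its contraction with $e_0$ vanishes. We write $v=e^1\wedge e^2\wedge e^3$.

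A $1$-form is \emph{admissible} if it is smooth off $S$ and equals $a_0e^0/H+a_ie^i$ on the collar, with smooth coefficients. In that case
\begin{equation}\label{Star}
*a=Ha_0\,v-a_i\,e^0\wedge\star e^i .
\end{equation}
Write a $2$-form as $\alpha=e^0\wedge\alpha'+\alpha''$, with $\alpha'$ and $\alpha''$ horizontal. It is anti-self-dual if and only if $\alpha''+H\star\alpha'=0$. If $\equiv$ denotes equality modulo the span of the $X^i$, then $\alpha\equiv\alpha''-H\star\alpha'$.

Parts (i) and (ii) of the next result exclude logarithmic terms at the fold. Part (iii) is a version of the smoothness criterion of \cite{NR}.

\begin{proposition}\label{Poles}
Let $X$ be a folded triple and let $L$ be a smooth function on the collar. Let $\cA$ be an admissible $1$-form on the collar such that $K:=\cA_0>0$ and $\Theta=d\cA$ is anti-self-dual. Put
\[
Z=\frac{K^2}H+L,\qquad\omega_s=\Big(\frac{K^3}{H^2}+\frac{3KL}{2H}\Big)e^0,
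\]
and let $\sigma$ be the horizontal form with $\sigma\equiv\frac32Z\Theta-d\omega_s$.
\begin{enumerate}
\item[(i)] The forms $\sigma$ and $\cM=d*dZ+\Theta\wedge\Theta$ extend smoothly across $S$.
\item[(ii)] If $\cM=0$, then $*^{-1}d\sigma$ is admissible.
\item[(iii)] If $\omega-\omega_s$ is smooth, then the fields {\rm(\ref{Ansatz})} extend smoothly across $\R\times S$, and $\g$ is Lorentzian there.
\end{enumerate}
\end{proposition}

\begin{proof}
The function $W=K^2+HL$ is positive near $S$. Replace $e^0$ by $W^{-1/2}e^0$ and $e^i$ by $W^{1/2}e^i$. Then (\ref{Folded}) holds with $f=H/W=1/Z$ in place of $H$. Expanding $W^{1/2}$ and $W^{3/2}$ in powers of $H$ gives
\[
\cA=f^{-1}e^0+B,\qquad\omega_s=f^{-2}e^0+\beta_0,
\]
with $B$ and $\beta_0$ smooth. If $\omega=f^{-2}e^0+\beta$, then
\[
\g=-f^2(dt+\beta)^2-2e^0(dt+\beta)+\sum_i(e^i)^2,\qquad2F=d\big(f(dt+\beta)-B\big),
\]
which proves (iii).

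By (\ref{Star}), assertion (ii) means that $e^0\wedge d\sigma=0$ at the points of $S$. The term $\beta_0$ contributes $-d\beta_0+\varphi_iX^i$ to $\sigma$, with $\varphi_i$ smooth, and $e^0\wedge X^i=0$ on $S$. So we may assume $\beta_0=0$.

For a horizontal form $\alpha$, write $d\alpha=\partial\alpha+e^0\wedge\dot\alpha$, where the dot is the Lie derivative along $e_0$. Write also $de^0=e^0\wedge\pi+q$ and $dB=e^0\wedge b+c$, with $\pi,q,b,c$ horizontal, and put $s=\dot e^i\wedge e^i$. The equations $dX^i=0$ read
\begin{equation}\label{Closed}
\partial e^i=\pi\wedge e^i+(f\star e^i)^{\cdot},\qquad q\wedge e^i+\partial(f\star e^i)=0 .
\end{equation}
The first gives $\partial\star e^i=2\pi\wedge\star e^i-fs\wedge e^i$. The second then becomes
\begin{equation}\label{I}
q+\star\partial f+2f\star\pi=f^2s .
\end{equation}
We have $\Theta=e^0\wedge(f^{-2}\partial f+f^{-1}\pi+b)+f^{-1}q+c$. By (\ref{I}), its anti-self-duality is equivalent to
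\begin{equation}\label{II}
c=\star\pi-f(s+\star b).
\end{equation}
Moreover
\[
\tfrac32Z\Theta\equiv-3\star(f^{-2}\partial f+f^{-1}\pi+b),\qquad d(f^{-2}e^0)\equiv f^{-2}(q-2\star\partial f)-f^{-1}\star\pi .
\]
Subtracting and using (\ref{I}) gives $\sigma=-(s+3\star b)$, which is smooth.

Next, $*dZ=-\dot fv+f^{-2}e^0\wedge\star\partial f$ and $\Theta\wedge\Theta=d\big(e^0\wedge(f^{-2}q+2f^{-1}c)\big)+dB\wedge dB$. Equations (\ref{I}) and (\ref{II}) yield
\[
\cM=-d\big(\dot fv+e^0\wedge(s+2\star b)\big)+dB\wedge dB .
\]
This proves (i). Since $c=\star\pi$ on $S$, it also gives
\begin{equation}\label{MonS}
\cM=e^0\wedge\big(\partial(s+2\star b)-(\dot fv)^{\cdot}-\pi\wedge s\big)\qquad\text{on }S.
\end{equation}
The identity $d^2=0$ implies $\partial\dot\alpha=(\partial\alpha)^{\cdot}+\pi\wedge\dot\alpha$. Therefore
\[
\partial s=\pi\wedge s+(\partial e^i\wedge e^i)^{\cdot}-2\dot e^i\wedge\partial e^i .
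\]
By (\ref{Closed}), we have $\partial e^i\wedge e^i=3\dot fv+2f\dot v$ everywhere, and $\dot e^i\wedge\partial e^i=-\pi\wedge s+\dot f\dot v$ on $S$. Hence $\partial s=3\pi\wedge s+3(\dot fv)^{\cdot}$ on $S$. Now (\ref{MonS}) becomes $\cM=-\frac23e^0\wedge d\sigma$ on $S$, which proves (ii).
\end{proof}

The same proof applies to data of class $C^l$ with $l$ large, and loses a fixed number of derivatives.

\subsection{Function spaces}

Let $\cV$ be the module of smooth vector fields $V$ on $\Sigma$ with $\theta(V)=0$ on $S$. Away from the fixed points it has the basis $V_0=HT,V_1,V_2,V_3$, where $V_i$ is the horizontal lift of $\partial_i$. For $(i,j,l)$ cyclic,
\begin{equation}\label{Brackets}
[V_j,V_l]=\partial_iH\,T=-[V_0,V_i].
\end{equation}
Since $dH\neq0$ on $S$, H\"ormander's condition holds with one bracket. Indices $b,c$ run from $0$ to $3$.

A function is locally in the Folland--Stein space $S^m$ if its derivatives along at most $m$ fields of $\cV$ are locally in $L^2$. Off $S$ this is the Sobolev space $H^m$, and everywhere $S^{2m}\subset H^m$ locally. So $S^m$ is an algebra for large $m$. A $1$-form is measured on the collar by its components $a_b=a(V_b)$. For $i=0,1,2$, we let $S^m_i$ be the Hilbert space of objects which are locally in $S^m$ and satisfy $|x|^{i+j-1/2}\nabla^ju\in L^2$ near infinity, for $j\leq m$. This corresponds to the decay rate $|x|^{-3/2-i}$.

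By Moser's lemma, we can identify the collar equivariantly with $(-\epsilon,\epsilon)\times S^3$ in such a way that the first coordinate is $H$, that $\theta(\partial_H)=0$, and that $\theta|_S$ is the standard Hopf connection. Then $\cV$ is generated by $\partial_H$, $HT$ and the horizontal fields of $S^3$. Let $\Delta_b\geq0$ be the sub-Laplacian of $S^3$ and let $\Lambda=(1+\Delta_b)^{1/2}$. This operator commutes with $U(2)$, its powers define the Folland--Stein norms of $S^3$, and $|T|\leq C\Lambda^2$; see \cite{FS}. Choose $\eta\in C_c^\infty(-\epsilon/4,\epsilon/4)$ equal to $1$ near $0$, and set
\[
Eu=\eta(H\Lambda)(u|_S),\qquad Ru=(u-Eu)/H .
\]
Thus $Eu=u$ on $S$, and $Ru=u/H$ if $u$ vanishes on $S$.

\begin{lemma}\label{Hardy}
On the collar, the operators $E:S^m\to S^m$, $HE:S^m\to S^{m+1}$ and $R:S^m\to S^{m-1}$ are bounded for $m\geq1$. For $m$ large, $(u,w)\mapsto uw/H$ is a bounded bilinear map from the space $\{u\in S^m:u|_S=0\}$ to itself.
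\end{lemma}

\begin{proof}
Consider a joint eigenspace on which $\Lambda=\lambda$ and $|T|=\tau\lambda^2$, so that $\tau\leq C$. In the variable $s=\lambda H$, the $S^m$ norm is uniformly equivalent to
\[
\lambda^{m-1/2}\sum_{i+j\leq m}\|(\tau s)^i\partial_s^ju\|_{L^2(ds)} .
\]
The three operators become $\eta u(0)$, $\lambda^{-1}s\eta u(0)$ and $\lambda(u-\eta u(0))/s$. The one-dimensional trace and Hardy inequalities give the bounds. The last assertion follows from the identity $V(uw/H)=Vu\,Rw+Ru\,Vw-(VH)Ru\,Rw$ for $V\in\cV$.
\end{proof}

\subsection{The Dirac operator}

Fix an invariant volume form $\nu$ on $\Sigma$, equal to $\theta\wedge dy^1\wedge dy^2\wedge dy^3$ on the collar and to $\mathrm{vol}$ near infinity. We use it to identify $4$-forms with functions. The operators $I_ia=*^{-1}(a\wedge X^i_0)$ are anticommuting complex structures, and they act by constant matrices on the components $a_b$. Set
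\[
\cL u=d*du,\qquad Da=(d*a,\ da\wedge X_0^1,\ da\wedge X_0^2,\ da\wedge X_0^3).
\]
On the collar $\cL=\sum_bV_b^2$, and the components of $Da$ are
\begin{equation}\label{Dirac}
V_ba_b,\qquad V_0a_i-V_ia_0+V_ja_l-V_la_j\quad\text{for }(i,j,l)\text{ cyclic}.
\end{equation}
The formal adjoint is $D^*\varphi=-d\varphi_0+I_id\varphi_i$. Since $da\wedge X_0^i=d*I_ia$, we have $DD^*=-\cL$. For the same reason, the components of $DI_ia$ are those of $Da$, up to order and sign.

The map $\cL:S_0^{m+2}\to S_2^m$ is an isomorphism. Indeed, by Rothschild and Stein \cite{RS}, $\cL u\in S^m$ implies $u\in S^{m+2}$ locally, with estimates. Combined with the weighted estimates at infinity \cite{Ba}, this shows that $\cL$ has closed range. For $m=0$, its kernel and cokernel consist of smooth solutions of $\cL u=0$ which tend to zero at infinity. These vanish by Bony's maximum principle \cite{Bo}, and regularity gives the result for all $m$. Therefore
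\[
P=-D^*\cL^{-1}:S_2^m\to S_1^{m+1}
\]
is a right inverse of $D$, and $\Pi=1-PD$ projects $S_1^m$ onto $\cK^m=\ker D\cap S_1^m$.

\begin{lemma}\label{Kernel}
For $m\geq1$ the following hold.
\begin{enumerate}
\item[(i)] Elements of $\cK^m\otimes\mathbb{C}$ of pure weight have analytic components and lie in every $\cK^{m'}\otimes\mathbb{C}$. The weight $0$ does not occur.
\item[(ii)] The inclusion $\cK^{m+1}\subset\cK^m$ is compact, and $T:\cK^{m+2}\to\cK^m$ is an isomorphism.
\item[(iii)] Every sufficiently large weight occurs.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The operator $D$ is elliptic off $S$. For a fixed weight, (\ref{Dirac}) is an elliptic system with analytic coefficients on $\R^3\setminus\{y_0,y_1,y_2\}$. This gives the regularity. In weight $0$, the $a_b$ are harmonic functions which are $O(r_j^{-1/2})$ at the centres and tend to zero at infinity. So they vanish.

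(ii) The Euclidean Dirac operator has no homogeneous solution of degree $-5/2$. The weighted estimates at infinity therefore bound the norm of $a\in\cK^m$ by its $S^m$ norm on a fixed compact set. This gives the compactness. By (\ref{Brackets}), on the collar $D^*D+\cL$ is a smooth matrix times $T$. Hence $\|a\|_{m+2}\leq C(\|Ta\|_m+\|a\|_m)$ on $\cK^{m+2}$, and $T$ has closed range. By (i), it is injective and its range contains all finite Fourier sums.

(iii) Choose Euclidean coordinates centred at a zero of $H$, such that $H=cy^1+O(|y|^2)$ with $c>0$. In a suitable local gauge with $T=\partial_\psi$, the fields $V_0,\dots,V_3$ are
\[
cy^1T,\qquad\partial_1,\qquad\partial_2-\tfrac c2y^3T,\qquad\partial_3+\tfrac c2y^2T,
\]
up to $O(|y|^2)T$. For $\lambda=n/2$, put
\[
u=\exp\Big(i\lambda\psi-\tfrac{c\lambda}4\big(2(y^1)^2+(y^2)^2+(y^3)^2\big)\Big).
\]
The model fields satisfy $V_1u=iV_0u$ and $V_3u=-iV_2u$. So $(a_b)=(u,iu,0,0)$ solves the model equation. After multiplication by a fixed cutoff, we get a form $a$ of weight $n$ with $\|Da\|_{L^2}\leq C\|a\|_{L^2}$. Since $|T|\leq C\Lambda^2$, on the collar we have
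\[
\|PDa\|_{L^2}\leq C\lambda^{-1/2}\|PDa\|_{S^1}\leq C\lambda^{-1/2}\|a\|_{L^2}.
\]
Thus $\Pi a\neq0$ for large $n$.
\end{proof}

\subsection{Deformation of the base}

Let $\cF\subset\cK^m$ be a finite-dimensional real subspace, invariant under the circle. We follow Donaldson's formulation of the hyperk\"ahler equations in terms of triples \cite{Do}. A correction at the fold is needed to avoid a loss of derivatives.

\begin{proposition}\label{Base}
For small $\kappa\in\cF$ there is a smooth folded triple $X_\kappa$, with metric $h_\kappa=\delta+O(|x|^{-7/2})$, which reduces to $X_0$ for $\kappa=0$. The triple and its coframe {\rm(\ref{Folded})} depend equivariantly on $\kappa$. For each $m$, their deviations from the background depend smoothly on $\kappa$ near $0$ in the norm of $S^m_2$. Outside the collar, the derivative of $\kappa\mapsto X_\kappa$ at $0$ is $\kappa\mapsto(d\kappa,0,0)$.
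\end{proposition}

\begin{proof}
Take $m$ large. The unknown is a $3\times3$ matrix $s\in S_2^m$ which vanishes on $S$. Put
\[
\fa^i=\delta_{i1}\kappa+P(0,s_{i1},s_{i2},s_{i3})\in S_1^{m+1}.
\]
The commutator $[D,H]$ is an invertible matrix on the collar. Applying $E$ to components, define
\[
w'=-(E\fa_0^i)\,dy^i,\qquad w=w'-HE\big([D,H]^{-1}Dw'\big),\qquad a^i=\fa^i+I_iw .
\]
By Lemma \ref{Hardy}, $w\in S^{m+1}$. On $S$ we have $Dw=0$, and also $a^i_0=0$ because $(I_iw)_0=w_i$.

It follows that $a^i(T)=Ra_0^i\in S^m$. Hence $da^i(V_b,V_c)\in S^m$ and $da^i(T,V_j)\in S^{m-1}$. In particular $da^i(V_0,V_j)=0$ on $S$. Since $da^i\wedge X_0^j=0$ on $S$ as well, all the functions $da^i(V_b,V_c)$ vanish on $S$. Now $da^i\wedge da^j$ is $H^{-1}$ times a quadratic expression in these functions. By Lemma \ref{Hardy}, it lies in $S^m_2$ and vanishes on $S$. The implicit function theorem therefore gives a unique small solution $s(\kappa)$ of
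\begin{equation}\label{HK}
2s_{ij}+da^i\wedge da^j=0,
\end{equation}
and $s(\kappa)=O(|\kappa|^2)$. By uniqueness it is equivariant, and independent of $m$ near $\kappa=0$.

Put $X^i_\kappa=X^i_0+da^i$. We have $dI_iw\wedge X_0^j+dI_jw\wedge X_0^i=-2\delta_{ij}\,d*w$. So (\ref{HK}) shows that $X_\kappa^i\wedge X_\kappa^j$ is proportional to $\delta_{ij}$. On the collar, the matrices $H^{-1}X^i_\kappa(V_b,V_c)$ are close in $S^{m-1}$ to the standard constant triple. They take the standard form in a unique nearby basis $V_b'$ of $\cV$ with $V'_0$ a positive multiple of $V_0$. The coframe dual to $(V_0'/H,V_1',V_2',V_3')$ satisfies (\ref{Folded}).

It remains to prove smoothness. For the directions tangent to $S$ we use Angenent's parameter trick \cite{An}. Let $Y\in\mathfrak u(2)$. Multiply it by a cutoff function of $H$ equal to $1$ for $|H|\leq\epsilon/2$, and let $\phi_\tau$ be the resulting flow. This flow preserves $H$ and $\cV$, and commutes with $E$ and $R$. So $\phi_\tau^*s$ solves (\ref{HK}) with the smooth data $X_0,\nu,V_b,\kappa$ replaced by their pullbacks. That equation depends smoothly on $\tau$, and $\phi_\tau^*s$ is continuous in $\tau$. By the implicit function theorem, $\tau\mapsto\phi_\tau^*s\in S_2^m$ is smooth. Thus $s$, $\fa^i$ and $a^i$ keep their regularity near $S$ after any number of tangential derivatives. In particular $w$, which depends only on $\fa^i|_S$, is smooth.

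Write $da^i=u_{ij}X_0^j+\gamma^i$, with $\gamma^i$ anti-self-dual. We have
\[
da^i\wedge X_0^j+\tfrac12da^i\wedge da^j=dI_iw\wedge X_0^j,
\]
and the right-hand side is smooth, small and divisible by $H$. On the collar, let $\gamma$ denote the coefficients of the $\gamma^i$ in the basis $\theta\wedge dy^j-H\star dy^j$. The last equation expresses $u$ as a smooth function of the point and of $\gamma$. So $d(da^i)=0$ is a quasilinear first order system for $\gamma$. Its symbol is injective off $S$, and $\gamma$ is smooth there.

Near $S$ we evaluate this system on triples of the fields $V_b$. Exterior multiplication by $dH$ is injective on anti-self-dual forms, so we get
\[
H\partial_H\gamma=F_0(H,\vartheta,\gamma)+HF_1(H,\vartheta,\gamma,\partial_\vartheta\gamma),\qquad\vartheta\in S^3,
\]
with $F_0$ and $F_1$ smooth. The matrix $A=\partial_\gamma F_0|_S$ has a bound which depends only on the background. Suppose that $\gamma$ is $C^j$ in $H$ with values in $C^\infty(S^3)$, for some $j>|A|+1$. This holds initially if $m$ was chosen large. For $H\neq0$, the function $z=\partial_H^j\gamma$ satisfies
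\[
H\partial_Hz+(j-A)z=g_0(\vartheta)+Hg_1(H,\vartheta),
\]
where $g_0$ is smooth and $g_1$ is continuous with values in $C^\infty(S^3)$. The only bounded solution is
\[
z=(j-A)^{-1}g_0+H\int_0^1\tau^{j-A}g_1(\tau H,\vartheta)\,d\tau .
\]
Substituting this into the equation shows that $\partial_Hz$ is continuous across $S$. By induction on $j$, $\gamma$ is smooth.
\end{proof}

We write $\cL_\kappa,D_\kappa,P_\kappa,\Pi_\kappa$ for the operators defined by $X_\kappa$. They act on the same spaces as before, and depend smoothly on $\kappa$ in operator norm.

\section{Proof of the main theorems}\label{Proofs}

\subsection{Removing the obstructions}

Fix a large $m$. We first construct approximate solutions of (\ref{System}) on $(\Sigma,X_\kappa)$. They depend on small parameters $\kappa\in\cF$, $\mu\in\R$ and $a\in\cK^m$, and on $k$ near $k^0$. Put
\[
\Theta=\Theta_k+d\tilde a,\qquad\tilde a=\Pi_\kappa a-P_\kappa\big(0,\Theta_k\wedge X_\kappa^1,\Theta_k\wedge X_\kappa^2,\Theta_k\wedge X_\kappa^3\big)\in S_1^m .
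\]
This makes sense because $\Theta_k$ has an invariant admissible primitive $\cA_k$ on the collar: the harmonic function $\sum k_j/r_j$ has no pole inside $\{H=0\}$. The form $\Theta$ is closed and anti-self-dual. From now on $\cA=\cA_k+\tilde a$, and $K=\cA(He_0)>0$.

Let $B$ be a small invariant ball around $p$, and let $\zeta_p$ be an invariant cutoff supported in $B$ and equal to $1$ near $p$. Let $\rho$ be the $h_\kappa$-distance from $p$, and let $G\sim\rho^{-2}$ be the Dirichlet Green function of $B$ with pole $p$. Solve
\begin{equation}\label{Chi}
(dd^*+d^*d)\chi=3G\Theta
\end{equation}
for an anti-self-dual form $\chi\in W^{2,3/2}(B)$ vanishing on $\partial B$, and put $\omega_p=d^*\chi$. Then $(d\omega_p)^-=\frac32G\Theta$. By the usual estimates for Green kernels, $G$ is comparable to $\rho^{-2}$ and $|\omega_p|\leq C\rho^{-1}$ near $p$, uniformly in the parameters. Away from $p$, both depend smoothly on the parameters.

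Now set
\begin{equation}\label{Zomega}
Z=L+\zeta\frac{K^2}H+\mu\zeta_pG,\qquad\tilde\omega=\zeta\Big(\frac{K^3}{H^2}+\frac{3KL}{2H}\Big)e^0+\mu\zeta_p\omega_p .
\end{equation}
The function $L$ is determined by $L-1\in S_0^{m-1}$ and by the equation $d*dZ+\Theta\wedge\Theta=0$ off $S\cup\{p\}$. Let $\sigma\equiv\frac32Z\Theta-d\tilde\omega$ be $\zeta$ times the horizontal representative plus $1-\zeta$ times the anti-self-dual one. It equals $\frac32L\Theta$ near $p$, so it is regular there. Finally, let
\[
J=*^{-1}d\sigma .
\]

\begin{lemma}\label{Counting}
The function $L-1\in S_0^{m-1}$ and the forms $\sigma\in S_2^{m-2}$ and $J\in S_1^{m-4}$ are well defined. They depend smoothly and equivariantly on $(\kappa,\mu,k,a)$.
\end{lemma}

\begin{proof}
Only a neighbourhood of $S$ needs attention. Say that a function has \emph{order} $w$ if it equals $\sum_{i=0}^wH^{-i}u_i$, where $u_i\in S^{m-w+i}$ depends smoothly on the parameters. Orders add under products. A field of $\cV$ or a factor $H^{-1}$ raises the order by one, and any smooth vector field raises it by at most two. If a function of order $w$ is bounded, then it equals $\sum R^iu_i$. By Lemma \ref{Hardy}, it then depends smoothly on the parameters in $S^{m-w}$.

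The components of $\cA$ have order $0$, and $\Theta(V_b,V_c)$ has order $1$. So $\cL_\kappa(K^2/H)+\Theta\wedge\Theta$ has order $3$. It is bounded by Proposition \ref{Poles}(i). Applying $\cL_\kappa^{-1}$ gives $L-1\in S_0^{m-1}$. Then $Z$ and $\tilde\omega(V_b)$ have order $1$, and $\sigma$ has order $2$. By (\ref{Star}), the components of $J$ have order $4$. The components of $\sigma$ and $J$ are bounded by Proposition \ref{Poles}(i) and (ii).
\end{proof}

To solve the last equation of (\ref{System}), we need functions $\varphi_i$ such that
\[
\Omega=\sigma+\varphi_iX^i_\kappa
\]
is exact. Take $\varphi=\cL_\kappa^{-1}D_\kappa J$. Then $\varphi_0=0$, because $d*J=0$. Therefore $*^{-1}d\Omega=J+D_\kappa^*\varphi=\Pi_\kappa J$. Since $\Pi_\kappa$ is close to $\Pi$, the form $\Omega$ is closed if and only if
\[
\cO(\kappa,\mu,k,a):=\Pi\,\Pi_\kappa J\in\cK^{m-4}
\]
vanishes.

\begin{proposition}\label{Fredholm}
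At $(0,0,k^0,0)$, the derivative $\partial_a\cO:\cK^m\to\cK^{m-4}$ is a Fredholm operator.
\end{proposition}

\begin{proof}
Let $\kappa=0$ and $\mu=0$, and work near $S$. We have $\Theta(T,V_i)=T\cA_i-V_i(K/H)$, and $d(u\theta)\equiv H^2V_i(u/H)\star dy^i$ for any function $u$. With $W=K^2+HL$, it follows that $\sigma=\sigma_i\star dy^i$, where
\[
\sigma_i=-3W\,T\cA_i+\tfrac32(L\,V_iK-K\,V_iL),\qquad J_0=H^{-1}V_i\sigma_i,\qquad J_i=-T\sigma_i .
\]
Let a prime denote the derivative in the direction $a\in\cK^m$ at the background. There $K$ and $L$ are invariant harmonic functions, and $K'=a_0$. Equations (\ref{Brackets}) and (\ref{Dirac}) give
\[
V_ia_i=-HTa_0,\qquad\cL a_0=2\,\partial_iH\,Ta_i .
\]
The linearized equation for $Z$ is
\[
\cL\big(2Ka_0/H+L'\big)=-4H\,\partial_i(K/H)\big(Ta_i-V_i(a_0/H)\big),
\]
and it reduces to $\cL L'=-4\,\partial_iK\,Ta_i$. Away from $S$, the function $\cL L'$ involves at most two derivatives of $a$. So $a\mapsto L'$ is bounded from $\cK^{m-1}$ to $S_0^{m-1}$. Substituting these identities, we find
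\begin{equation}\label{Key}
\begin{aligned}
J_0'&=3W\,T^2a_0-3\,\partial_iL\,Ta_i-\tfrac32V_0T(La_0-KL'),\\
J_i'&=3W\,T^2a_i-\tfrac32T\big(L'\partial_iK+L\,V_ia_0-a_0\partial_iL-K\,V_iL'\big).
\end{aligned}
\end{equation}

Let $\tilde W$ be a smooth positive invariant function on $\Sigma$, equal to $W$ near $S$ and to $1$ near infinity. Near $S$, the field $T$ counts as two derivatives, so the remaining terms in (\ref{Key}) have order at most three. Away from $S$, both $J'$ and $T^2a$ lose at most two derivatives. Hence $a\mapsto J'-3\tilde WT^2a$ is bounded from $\cK^{m-1}$ to $S_1^{m-4}$. By Lemma \ref{Kernel}(ii),
\[
\partial_a\cO=3\,\Pi\tilde W\,T^2+\text{a compact operator},
\]
and $T^2:\cK^m\to\cK^{m-4}$ is an isomorphism.

For $b\in\cK^{m-4}$ we have $\Pi\tilde W^{-1}\Pi\tilde Wb=b-\Pi\tilde W^{-1}P[D,\tilde W]b$. The last term gains one derivative, so it is compact. The same holds with $\tilde W$ and $\tilde W^{-1}$ exchanged. Thus $\Pi\tilde W$ is Fredholm on $\cK^{m-4}$.
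\end{proof}

The kernel and cokernel of $\partial_a\cO$ are finite-dimensional representations of the circle. They do not depend on $\cF$, and by Lemma \ref{Kernel}(i) they do not contain the weight $0$. Fix an \emph{even} integer $N$ larger than the absolute values of their weights. From now on, $\cF$ and $a$ are taken to be $\mathbb{Z}_N$-invariant. By Lemma \ref{Kernel}(iii), the dimension of $\cF$ can still be arbitrarily large.

\begin{proposition}\label{Solution}
For small $(\kappa,\mu)$ there are $a$ and $k$, depending smoothly on $(\kappa,\mu)$ and equal to $0$ and $k^0$ at the origin, such that $\Omega$ is exact. For these values, $\tilde a$ is admissible, and $L$ and $\Omega$ are smooth.
\end{proposition}

\begin{proof}
On $\mathbb{Z}_N$-invariant forms, $\partial_a\cO$ is invertible. So $\cO=0$ has a unique small solution $a(\kappa,\mu,k)$. For $\kappa=0$ and $a=0$, the form $J$ has weight $0$, so $\Pi J=0$. Hence $a(0,0,k)=0$. By the injectivity of $\cL$, at these parameters $Z=Z_k$ and $\Omega=\Omega_k-d\tilde\omega$. Lemma \ref{Background} now allows us to solve the two equations $[\Omega]=0$ for $k$.

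By uniqueness, the solution is equivariant in $\kappa$. Since $\cF$ is finite-dimensional, the orbit of $\tilde a$ under the circle is a smooth curve in $S_1^m$. Thus $T^j\tilde a\in S_1^m$ for all $j$. The components of $D_\kappa\tilde a$ are smooth. The characteristic set of $D_\kappa$ consists of the multiples of $\theta$ over $S$, and $T$ is elliptic there. So the components of $\tilde a$ have empty wave front set. Proposition \ref{Poles} and the hypoellipticity of $\cL_\kappa$ then show that $L$, $\sigma$ and $\varphi$ are smooth.
\end{proof}

\subsection{The exterior region}

Near infinity, regard the equations for $Z$, $\Theta$ and $\varphi_iX^i_\kappa$ as Euclidean equations with faster decaying right-hand sides. No closed self-dual or anti-self-dual form on $\R^4\setminus\{0\}$ has coefficients which are homogeneous of degree in $(-4,0)$. The weighted theory \cite{Ba} therefore gives
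\begin{equation}\label{Asymptotics}
Z=1+Q|x|^{-2}+O(|x|^{-3}),\qquad\Theta=O(|x|^{-4}),\qquad\Omega=\Omega_{-4}+O(|x|^{-9/2}),
\end{equation}
where $\Omega_{-4}$ has degree $-4$. These expansions can be differentiated, and their terms depend smoothly on $(\kappa,\mu)$. For the background, $Q=24$.

We choose a primitive $\beta=O(|x|^{-3})$ of $\Omega$, by integrating from infinity in the end and using Hodge theory on the rest. We can arrange that it depends smoothly on $(\kappa,\mu)$, and that $\omega=\tilde\omega+\beta$ equals $\omega_0$ at the origin. Then (\ref{System}) holds off $S\cup\{p\}$.

Let $\mu\geq0$, and let $(\kappa,\mu)$ be small. Then $Zh_\kappa>0$. By Proposition \ref{Poles}(iii), formula (\ref{Ansatz}) defines a smooth solution of (\ref{SUGRA}). It lives on $\R\times\Sigma$ if $\mu=0$, and on $\R\times(\Sigma\setminus\{p\})$ if $\mu>0$.

Away from $p$, the metric $\g$ is uniformly close to the background metric. Near $p$, we have $\mu|\omega_p|\leq C\mu/\rho\leq C\sqrt{\mu Z}$. So the background inequality $|\omega|^2\leq cZ^3$ persists there, with a constant $c<1$. Since $\g^{-1}(dt,dt)=-Z^2+Z^{-1}|\omega|^2$, the slices are spacelike and the lapse is bounded. Near $p$ the induced metric is at least $(1-c)Zh_\kappa$, so the slices are complete. As $\partial_t$ is causal, the shift is bounded by the lapse. Causal curves thus have bounded speed, and the slices are Cauchy hypersurfaces.

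By (\ref{Asymptotics}), the induced metric is $(1+Q|x|^{-2})\delta+O(|x|^{-3})$ and the second fundamental form is $O(|x|^{-4})$. Also $F=Q|x|^{-3}\,d|x|\wedge dt+O(|x|^{-4})$. Hence the total charge is $Q$, and $\cE=Q$ and $\cP=0$. The six components of the angular momentum are linear functions of $\Omega_{-4}$.

\begin{remark}
The supercovariantly constant spinor extends smoothly across the fold. It is determined up to sign by its bilinears $1/Z$, $\partial_t$ and $X^i_\kappa$, which are smooth, and $\partial_t$ does not vanish. See also \cite[Section 4]{NR}.
\end{remark}

\subsection{The horizon}

Let $\mu>0$. Near $p$, the metric $h_\kappa$ is Ricci-flat and $\Theta$ is harmonic, so both are analytic in normal coordinates. We have to exclude logarithms at $p$.

\begin{lemma}\label{NoLog}
There are a function $U$ and a $2$-form $\chi_1$, both analytic near $p$, such that $G=U\rho^{-2}$ and $\omega_p+\rho^{-2}\iota_{\rho\partial_\rho}\chi_1$ is analytic.
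\end{lemma}

\begin{proof}
By (\ref{Chi}), the pair $(G,\chi)$ is a column of a fundamental solution of a Laplace-type system with analytic coefficients, whose coupling has order zero. Hadamard's construction \cite{Gu} gives
\[
G=U\rho^{-2}+G_1\log\rho,\qquad\chi=\chi_0+\chi_1\log\rho,
\]
with analytic coefficients. The pair $(G_1,\chi_1)$ solves the homogeneous system. Its Taylor coefficients are universal $SO(4)$-equivariant polynomials in the tensors $\nabla^j\Rm(p)$ and $\nabla^j\Theta(p)$. The function $G_1$ does not involve $\Theta$, and $\chi_1$ is linear in $\Theta$. We must show that $G_1=0$ and $d^*\chi_1=0$.

Let $[a,b]$ be the tensor product of the $a$-th and $b$-th symmetric powers of the two half-spin representations, so that $\Lambda^-=[0,2]$. Modulo products of lower derivatives, $\nabla^j\Rm$ lies in $[j,j+4]$ and $\nabla^j\Theta$ lies in $[j,j+2]$; see \cite[Section 5.10]{PR}. Give these tensors the scaling degrees $j+2$ and $j$. A monomial of scaling degree $w$ with $c$ curvature factors contains only representations $[a,b]$ with $a\leq w-2c$.

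Suppose that $G_1$ has a first nonzero Taylor term, of degree $l$. This term is a harmonic polynomial, so it lies in $[l,l]$, and it has scaling degree $l+2$. This forces $c=1$, and the only such monomial lies in $[l,l+4]$. This contradicts Schur's lemma, so $G_1=0$.

Consequently $\chi_1$ is harmonic, and $b=d^*\chi_1$ satisfies $d^*b=0$ and $(db)^-=0$. A first nonzero Taylor term of $b$, of degree $l$, solves the corresponding Euclidean system. It therefore lies in $[l+1,l-1]\oplus[l+1,l+1]$, and it has scaling degree $l+1$. This forces $c=0$, and the only such monomial lies in $[l+1,l+3]$. Hence $b=0$.
\end{proof}

Since $N$ is even, $h_\kappa$, $Z$, $\Theta$, $\omega_p$ and $\Omega$ are invariant under the geodesic symmetry at $p$. The function $L$ and the form $\Omega$ solve elliptic equations with analytic data near $p$, so they are analytic there. After adding a function to $t$, we may assume that $\beta$ is analytic and invariant near $p$.

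Put $r=\rho^2$. Invariant analytic functions and forms are analytic in $(r,\vartheta)\in[0,\epsilon)\times S^3$, and $\rho^{-2}\iota_{\rho\partial_\rho}=2\iota_{\partial_r}$. By Lemma \ref{NoLog}, $\omega$, $\Theta$ and $Y=rZ$ are analytic at $r=0$. Also $h_\kappa=dr^2/(4r)+r\gamma_r$, where $\gamma_r$ is analytic and $\gamma_0$ is the unit round metric. Ricci-flatness gives $\Delta\rho^{-2}=O(1)$. So the term of degree $0$ in $G$ is harmonic for the Euclidean metric, and is therefore constant. Hence $Y=\mu+z_0r+O(r^2)$, with $z_0$ constant.

Let $\lambda=\mu^{3/2}+\frac32\mu^{1/2}z_0r$, so that $Y^3-\lambda^2=O(r^2)$. Define a new coordinate $u$ by $dt=du-\lambda\,dr/(2r^2)$. Then
\begin{gather*}
\g=-\frac{r^2}{Y^2}(du+\omega)^2+\frac\lambda{Y^2}\,dr\,(du+\omega)+\frac{Y^3-\lambda^2}{4r^2Y^2}\,dr^2+Y\gamma_r,\\
2F=d\Big(\frac rY(du+\omega)-\frac{\lambda/Y-\mu^{1/2}}{2r}\,dr\Big)-\Theta .
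\end{gather*}
Both are analytic at $r=0$, and $\g$ is Lorentzian there. So they continue to small $r<0$ as a solution of (\ref{SUGRA}). The hypersurface $\{r=0\}$ is a degenerate Killing horizon, and future directed causal curves cross it only inwards. It is therefore the future event horizon. Its sections are round spheres of area $2\pi^2\mu^{3/2}$. This proves parts (i) and (ii) of Theorem \ref{BH}.

\subsection{Killing fields and moduli}

For $\kappa\in\cF$, let $h'_\kappa$ be the first variation of $h_0$ defined by the variation $(d\kappa,0,0)$ of $X_0$. It is analytic on $\Sigma_+$. Near $p$, it is the derivative of the family of Proposition \ref{Base}.

\begin{lemma}\label{Effective}
If $\Lie_\xi h_0=h'_\kappa$ for a vector field $\xi$ defined near $p$, then $\kappa=0$ and $\xi\in\R T$.
\end{lemma}

\begin{proof}
The equation expresses $\nabla^2\xi$ in terms of $\Rm*\xi$ and $\nabla h_\kappa'$. So $(\xi,\nabla\xi,1)$ is parallel for an analytic connection. As in Nomizu's theorem \cite{No}, $\xi$ extends to the simply connected manifold $\Sigma_+$. Integration along rays gives $\xi=O(|x|)$. We may treat each weight separately.

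In weight $0$, $\xi$ is a Killing field commuting with $T$. It preserves $|T|^2=1/H$ and the quotient metric $H|dy|^2$. So it projects to a Euclidean Killing field which preserves $H$. This projection vanishes, because the centres are not collinear. Thus $\xi$ is a multiple of $T$, and the factor is constant by Killing's equation.

Now let the weight be $n\neq0$. The variation $\Lie_\xi X_0-(d\kappa,0,0)$ does not change the metric, so it is an infinitesimal rotation of $X_0$. Since it is closed, the rotation is constant. Since $n\neq0$, it vanishes. Therefore
\[
\iota_\xi(X_0^2+iX_0^3)=d\Phi,
\]
where $\Phi$ is holomorphic for the complex structure of $X_0^1$, has weight $n$, and is $O(|y|)$.

This complex structure has the holomorphic function $y^2+iy^3$. It also has the standard meromorphic functions $z_\pm$ of weight $\mp1$ (see \cite{Le}), with
\[
|z_\pm|^2=\frac{(r_1\pm y^1)(r_2\pm y^1)}{r_0\pm y^1}.
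\]
For the appropriate sign, $\Phi/z_\pm^{|n|}$ is invariant. On a half-space $\{\pm y^1>C\}$ it is therefore an entire function of $y^2+iy^3$. On the cone $\pm y^1=2C+|y^2+iy^3|$ it is $O(|y|^{1/2})$, so it is constant. But $z_\pm$ has a pole over a half of the $y^1$-axis, which meets $\Sigma_+$. Hence $\Phi=0$. The same argument applies to $\bar\xi$, and so $\xi=0$.

It follows that $d\kappa=0$ on $\Sigma_+$, and then on $\Sigma\setminus S$ by analyticity. Thus $\kappa=d\phi$, where $\phi$ is a constant multiple of $\kappa(T)=\kappa_0/H$. The functions $V_i\phi=\kappa_i$ are bounded, which forces $\kappa_0=0$ on $S$. So $\phi$ is a smooth decaying solution of $\cL\phi=0$, and $\kappa=0$.
\end{proof}

Identify $(T_p\Sigma,h_\kappa)$ with $(T_p\Sigma,h_0)$ by the positive symmetric isometry. Let $\cJ(\kappa)$ be the Taylor polynomial of degree $l$ of $h_\kappa$ in the resulting normal coordinates. The group $O(4)$ acts on such polynomials, and $\cJ$ is equivariant under the circle. Let $T^\perp$ be the orthogonal complement of $T$ in $\mathfrak{so}(4)$, and consider
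\begin{equation}\label{Slice}
\cF\oplus T^\perp\ni(\kappa',A)\longmapsto d\cJ_\kappa(\kappa')+A\cdot\cJ(\kappa).
\end{equation}
At $\kappa=0$, the kernels of these maps decrease with $l$. Their intersection is trivial, by analyticity and Lemma \ref{Effective}. We can thus fix $l$ so that (\ref{Slice}) is injective for all small $\kappa$.

\begin{proposition}\label{NoKilling}
For small $\kappa\neq0$, the metric $h_\kappa$ has no nonzero Killing field on $\Sigma_+$. For small $\mu\geq0$, every Killing field of $\g$ is then a constant multiple of $\partial_t$.
\end{proposition}

\begin{proof}
Suppose that $h_{\kappa_j}$ has a Killing field $\xi_j\neq0$, where $0\neq\kappa_j\to0$. We may take each $\xi_j$ even or odd under the geodesic symmetry at $p$. After normalization, a subsequence converges near $p$ to a nonzero Killing field of $h_0$. By Lemma \ref{Effective}, we may assume that the limit is $T$. So $\xi_j$ is even for large $j$, and vanishes at $p$. After rescaling, $\xi_j=T+A_j$ in normal coordinates, with $A_j\in T^\perp$. By equivariance,
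\[
0=\xi_j\cdot\cJ(\kappa_j)=d\cJ_{\kappa_j}(T\kappa_j)+A_j\cdot\cJ(\kappa_j).
\]
Hence $T\kappa_j=0$, which contradicts Lemma \ref{Kernel}(i).

Let $\xi$ be a Killing field of $\g$. We use a standard consequence of Killing transport in an asymptotically flat end \cite[Proposition 2.1]{BC}, whose proof holds in every dimension. Along $\{t=0\}$, we have $\xi=O(|x|)$, and $\nabla\xi$ tends to an element of $\mathfrak{so}(4,1)$. If $\xi$ is bounded, it tends to a constant vector, and this vector vanishes only if $\xi=0$.

The scalar curvature of $\g$ is $|F|^2=-2Q^2|x|^{-6}+O(|x|^{-7})$, and $\xi$ annihilates it. So every bounded Killing field is a multiple of $\partial_t$. For a general $\xi$, the Killing field $[\partial_t,\xi]$ is bounded, and its limit is orthogonal to $\partial_t$. It therefore vanishes.

Thus $\xi$ projects to a Killing field of $h_\kappa$ on $\Sigma_+\setminus\{p\}$. The projection extends over $p$ by \cite{No}, so it is zero. Then $\xi$ is a multiple of $\partial_t$, and the factor is constant by Killing's equation.
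\end{proof}

This proves part (iii) of Theorem \ref{BH}. To prove (iv), take $\dim\cF\geq d+13$ and fix a small $\mu\geq0$. The charge and the angular momentum define a smooth map from a punctured neighbourhood of $0$ in $\cF$ to $\R^7$. On an open set where its rank is constant, choose a level set. It has dimension at least $d+6$, and $\cJ$ embeds it.

Let $\iota$ be a finite system of $O(4)$-invariant polynomials which separates orbits. The orbits have dimension at most $6$. So on an open subset of the level set where $\iota\circ\cJ$ has constant rank, this rank is at least $d$. We obtain a $d$-dimensional submanifold of parameters on which the jets $\cJ(\kappa)$ lie in distinct $O(4)$-orbits. This is the required family.

By Proposition \ref{NoKilling}, an isometry between two of the exteriors maps $\partial_t$ to a multiple of itself. It preserves the asymptotically flat end, which is the only end where $\g(\partial_t,\partial_t)$ does not tend to zero. So the multiple is $\pm1$, and the isometry induces an isometry between the metrics $h_\kappa$ on $\Sigma_+$. If $\mu>0$, the point $p$ corresponds to the other end and is fixed. The two parameters are then equal, and Theorem \ref{BH} is proved.

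If $\mu=0$, the image of $p$ is an isolated fixed point of an isometric involution. The isometry group of $(\Sigma_+,h_\kappa)$ is a Lie group of dimension zero, so there are only countably many such points. Each of them corresponds to at most one member of the family. This proves Theorem \ref{Solitons}.

\section{Perspectives}

Our solutions lie near one explicit soliton, and they keep a finite symmetry group $\mathbb{Z}_N$. This group was used twice: to avoid the finitely many low frequencies where the linearized obstruction might degenerate, and to make the horizon analytic. We do not know whether a regular black hole of this theory can have no discrete symmetry at all. Formula (\ref{Key}) holds at any regular fold of a Gibbons--Hawking solution, so we expect the same flexibility for the other folded solutions in \cite{KL}.

The magnetic field and the Chern--Simons term are essential in the construction. Our results therefore do not decide the equality case of the purely electric theorem of \cite{R1}. They show that a description of the equality case which includes magnetic fields in space dimension four must allow infinitely many moduli.

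\end{document}
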